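# Hamilton decompositions of the middle levels graphs and the odd graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all sufficiently large $k$, the middle levels graph $M_k$ and the odd graph $O_k$ can each be decomposed into Hamilton cycles and at most one perfect matching. For large $k$ this settles a problem of Meredith and Lloyd and of Biggs from the 1970s, and its analogue for the middle levels. Previously, not even two edge-disjoint Hamilton cycles were known in these graphs for general $k$.

## 1. Introduction

The *middle levels graph* $M_k$ has as vertices the subsets of $[2k+1]$ of size $k$ or $k+1$, with adjacency given by inclusion. The *odd graph* $O_k$ has as vertices the $k$-subsets of $[2k+1]$, with adjacency given by disjointness. Both are regular of degree $d=k+1$, which is logarithmic in the number of vertices. A *Hamilton decomposition* of a $d$-regular graph is a partition of its edges into $\lfloor d/2\rfloor$ Hamilton cycles and, if $d$ is odd, one perfect matching.

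**Previous results.** Mütze and Weber [15] constructed a large family of 2-factors of $M_k$, in the hope of finding a Hamilton cycle among them. Mütze [13] then proved that $M_k$ is Hamiltonian, with at least $\frac14 2^{2^{\lfloor (k+1)/4\rfloor}}$ Hamilton cycles. Mütze, Nummenpalo and Walczak [14] proved that $O_k$ is Hamiltonian for $k\ge3$, with at least $2^{2^{k-6}}$ Hamilton cycles for $k\ge 6$. Merino, Mütze and Namrata [12] extended Hamiltonicity to all connected Kneser graphs other than the Petersen graph.

The Hamilton decomposition problem was raised for $O_k$ by Meredith and Lloyd [11] and by Biggs [2]. For $M_k$ it appears in Gould's survey [5]. It is restated in [12, Section 6], where the authors note that even two edge-disjoint Hamilton cycles are not known in either family.

General theorems do not reach these graphs. The decomposition theorem of Kühn and Osthus [8] needs linear degree. Bradač and Janzer [3] find $\Omega(D^{1-1/t})$ edge-disjoint Hamilton cycles in the Kneser graph $K(2k+t,k)$ of degree $D$, but only when $t$ exceeds a large constant. The odd graph is the case $t=1$.

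**New results.**

**Theorem 1.** *There is $k_0$ such that, for all $k\ge k_0$, both $M_k$ and $O_k$ have a Hamilton decomposition. Moreover, each $G\in\{M_k,O_k\}$ has $d^{(1-o(1))|E(G)|}$ Hamilton decompositions and $d^{(1-o(1))|V(G)|}$ Hamilton cycles.*

The order of $O_k$ is odd exactly when $k+1$ is a power of 2, and an even cycle splits into two matchings. So Theorem 1 also settles Biggs's edge-colouring problem [1] for large $k$.

**Corollary 2.** *For $k\ge k_0$, the chromatic index of $O_k$ is $k+1$, unless $k+1$ is a power of 2, in which case it is $k+2$.*

The constant $k_0$ is very large, and we make no claim for smaller $k$.

**Outline.** We split $G$ exactly into regular oriented graphs, each of which winds around a cyclic sequence of layers (Section 5). König's theorem splits such a graph into 2-factors whose cycles pass through every layer. In a short stretch of layers, we choose the edges of a given 2-factor so that it contains many *switches* (Section 4). A switch exchanges edges among three 2-factors. It can join two cycles of the first without changing the number of cycles in the other two. This lets us make all the 2-factors Hamiltonian at once (Section 6).

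Joining cycles by local exchanges is the strategy of [13, 14]. Building factors from matchings between consecutive layers is a standard device; see [4]. Repeated halving by means of the Kadison–Singer theorem is used in [7].

## 2. Notation and tools

Asymptotics refer to $k\to\infty$, and all error terms are uniform. Put $N=\binom{2k+1}{k}$ and
$$m=\lceil\log^2 d\rceil,\qquad F=4^{\lceil(\log\log d)^2\rceil}.$$
Fix a prime $L\in[F^6,2F^6]$, and put
$$Q=LF^2,\qquad s=d/Q.$$
We write $a\lesssim b$ if $a\le(\log d)^{O(1)}b$. Note that $F$ exceeds every fixed power of $\log d$, while $Q=d^{o(1)}$.

Write $M=M_k$, and call its two levels *lower* and *upper*. The group $\Gamma=\mathrm{Sym}(2k+1)$ preserves the levels and is transitive on the $Nd=e^{O(d)}$ edges. The graph $M$ has no 4-cycle. It has at most $2d$ walks of length 3 between any two vertices, and $O(d^3)$ closed walks of length 6 at any vertex. Its eigenvalues are $\pm1,\dots,\pm d$, so its Laplacian has spectral gap 1.

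Let $H\subseteq M$. For a real function $x$ on edges, put $\partial x(v)=\sum_{e\ni v}x(e)$. For functions $b,\varphi$ on vertices and an edge $uv$ with $u$ lower, put
$$\langle b,\varphi\rangle=\sum_{\text{lower}}b\varphi-\sum_{\text{upper}}b\varphi,\qquad \nabla\varphi(uv)=\varphi(u)-\varphi(v),\qquad \|\varphi\|_H=\sum_{e\in H}|\nabla\varphi(e)|.$$
Thus $\langle\partial x,\varphi\rangle=\sum_e x(e)\nabla\varphi(e)$. Call $b$ *balanced* if $\langle b,1\rangle=0$.

Besides classical theorems and standard concentration inequalities, we use the following tools.

**(T1) Flows.** Given capacities $c\ge0$, there is $x$ with $\partial x=b$ and $|x|\le c$ if and only if $|\langle b,\varphi\rangle|\le\sum_e c(e)|\nabla\varphi(e)|$ for all $\varphi$. It suffices to test indicator functions. If $\partial x$ is integral, each value of $x$ can be rounded up or down to an integer without changing $\partial x$.

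**(T2) Local lemma** (see [6] for the last assertion). Suppose that each bad event depends on at most $h$ of a family of independent variables. Suppose also that the bad events depending on any one variable have total probability at most $1/(4h)$. Then with positive probability no bad event occurs. If $W\ge0$ depends on $j$ variables, then $\mathbb E(W\mid\text{no bad event})\le 2^j\,\mathbb EW$.

**(T3) A tail bound.** Suppose $W_i\in[0,w]$, and $\mathbb E\prod_{i\in I}W_i\le\prod_{i\in I}\lambda_i$ for all $I$. If $\lambda\ge\sum\lambda_i$, then $\Pr(\sum W_i\ge3\lambda)\le e^{-\lambda/w}$. This follows from $e^{W_i/w}\le1+2W_i/w$ and Markov's inequality.

**(T4) Random trees** [9, Chapter 4]. For a uniform spanning tree $T$ of a connected graph, $\Pr(e\in T)$ is the effective resistance of $e$. Also $\Pr(A\subseteq T)\le\prod_{e\in A}\Pr(e\in T)$ for every edge set $A$.

**(T5) Splitting a graph.** Suppose all edges of a connected graph have effective resistance at most $\delta$. Let $n$ be a power of 2 with $n\delta=o(1)$. Then the edges can be split into $n$ spanning subgraphs, each with Laplacian quadratic form $(1+o(1))/n$ times the original one.

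Indeed, Marcus, Spielman and Srivastava [10, Corollary 1.5] show that vectors with $\sum u_eu_e^*=I$ and $\|u_e\|^2\le\delta$ can be split into two parts, each with $\|\sum u_eu_e^*\|\le(2^{-1/2}+\sqrt\delta)^2$. Applied to the normalized edge vectors, this halves the Laplacian up to a factor $1\pm5\sqrt\delta$. On iterating, the resistances after $i$ rounds are at most $2^{i+1}\delta$, and the relative errors sum to $O(\sqrt{n\delta})$.

The same approximation then holds for cuts and degrees. By decomposing $\varphi$ into level sets, it holds for $\|\varphi\|_H$ too.

## 3. Short paths in $M$

For a nonempty vertex set $R$, let $\Gamma_R$ be the subgroup fixing each member of $R$. A vertex $v$ is *free over $R$* if some element of $[2k+1]$ lies in every member of $R$ but not in $v$, or in $v$ but in no member of $R$. If moreover $R\cup\{v\}$ has bounded size and diameter, then the $\Gamma_R$-orbit of $v$ has size $\Omega(d)$. When $R$ is a single vertex or an edge, every vertex outside $R$ is free over $R$.

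### Wires

Let $u$ be lower and $v$ upper, at distance $j\le17$, and put $t=(19-j)/2$. Choose uniformly at random distinct $y_1,y_2\in u\cap v$, distinct $z_0,\dots,z_t\notin u\cup v$, and a shortest $u$–$v$ path. Starting from $u$:

1. add $z_0$, delete $y_1$, add $z_1$, delete $y_2$;
2. for $i=2,\dots,t$, add $z_i$ and delete $z_{i-1}$;
3. perform the $j$ changes of the shortest path;
4. delete $z_0$, add $y_1$, delete $z_t$, add $y_2$.

The result is a random $u$–$v$ path of length 25, called a *wire*. It is uniform on an orbit of $\Gamma_{\{u,v\}}$, and its interior vertices are free over $\{u,v\}$.

Suppose that, given its ends, a wire is conditioned on an event of probability at least $Q^{-O(1)}$. Then the following hold.

**(W1)** Given the ends, any fixed vertex is an interior vertex with probability at most $d^{-1+o(1)}$.

**(W2)** If the ends are random, and each takes any fixed value with probability at most $d^{-4+o(1)}$, then the wire contains any fixed vertex with probability at most $d^{-3+o(1)}$.

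For (W2), a vertex at least three steps from both ends determines at least three of the chosen elements $y_i,z_i$. For a fixed vertex to be one or two steps from an end, that end must be one of $O(d^2)$ vertices, and then (W1) applies.

### Routing

A subgraph $H\subseteq M$ with vertex set $U$ is *$\kappa$-rich* if:

- for every $u\in V(M)$, at least a $\kappa$-fraction of the vertices at distance 4 from $u$ lie in $U$;
- for all lower $u\in U$ and upper $v\in U$ at distance at most 9, the $u$–$v$ wire lies in $H$ with probability at least $\kappa$.

We say *rich* when $\kappa\ge Q^{-O(1)}$.

Put $u^*=u$ if $u\in U$. Otherwise let $u^*$ be a uniform vertex of $U$ at distance 4 from $u$. For an edge $e=uv$ of $M$, choose $u^*,v^*$ independently and join them by a wire conditioned to lie in $H$. Let $\rho_e(f)$ be the probability that this wire contains the edge $f$.

We extend any function $\varphi$ on $U$ to $V(M)$ by $\varphi(u)=\mathbb E\varphi(u^*)$. Then
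$$|\nabla\varphi(e)|\le\sum_{f\in H}\rho_e(f)|\nabla\varphi(f)|.\tag{1}$$

**Lemma 3.** *Let $H$ be $\kappa$-rich, with vertex set $U$.*

*(a) If $x$ is a function on $E(M)$ and $\partial x$ vanishes outside $U$, then $\partial x=\partial x'$ for some $x'$ supported on $H$ with $\|x'\|_\infty\le100\kappa^{-3}\|x\|_\infty$.*

*(b) Suppose also that $E(H)=E^+\sqcup E^-$, and that each wire in the definition of richness follows each of the two patterns alternating between $E^+$ and $E^-$ with probability at least $\kappa$. Then in (a) we may take $x'\ge0$ on $E^+$ and $x'\le0$ on $E^-$.*

*(c) The Laplacian of $H$ has spectral gap at least $\kappa^3/2500$.*

*Proof.* Consider the four unconditioned experiments in which each end of $e$ is either kept or moved to a uniform vertex at distance 4, and a wire is then drawn. By edge-transitivity, each experiment, summed over $e$, uses every edge 25 times in expectation. Conditioning costs a factor of at most $\kappa^{-3}$. Hence $\sum_e\rho_e(f)\le100\kappa^{-3}$.

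For (a), put the values $x(e),-x(e),\dots,x(e)$ along the wire of $e$, take expectations, and sum over $e$. This moves the value $\partial x(u)$ to $u^*$, and so leaves $\partial x$ unchanged. For (b), condition the wire of $e$ on the pattern that matches the sign of $x(e)$.

For (c), let $\bar\varphi$ be the mean of $\varphi$ on $U$. The spectral gap of $M$ and Cauchy–Schwarz give
$$\sum_U(\varphi-\bar\varphi)^2\le\sum_{e\in M}\nabla\varphi(e)^2\le25\sum_{e,f}\rho_e(f)\nabla\varphi(f)^2\le2500\kappa^{-3}\sum_{f\in H}\nabla\varphi(f)^2.\qquad\square$$

In particular, in a rich graph, a set $A$ containing at most half of the vertices is left by at least $d^{-o(1)}|A|$ edges.

**Lemma 4.** *Let $H$ be rich, with all degrees $(1+o(1))r$, where $r=d^{1-o(1)}$. Put $(Pb)(v)=\sum_{uv\in H}b(u)/\deg_H u$.*

*(a) All effective resistances in $H$ are $O(1/r)$.*

*(b) Every balanced $b$ on $V(H)$ equals $\partial x$ for some $x$ on $E(H)$ with*
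$$\|x\|_\infty\le O(\|b\|_\infty/r)+d^{o(1)}\|P^3b\|_\infty.$$

*(c) The entries of $P^3$ are $O(d/r^3)$, and the squares of the entries in any row sum to $O(d^3/r^6)$.*

*Proof.* (a) Spread a unit flow from a vertex along two steps of the non-backtracking random walk. This has energy $O(1/r)$. As there are no 4-cycles, the resulting distribution has squared $\ell_2$-norm $O(r^{-2})$. By Lemma 3(c), any two such distributions are joined by a flow of energy $d^{o(1)}r^{-2}=o(1/r)$.

(b) Put $b'=b-Pb+P^2b$ and $x_0(uv)=b'(u)/\deg u+b'(v)/\deg v$. Then $\partial x_0=b+P^3b$. So $P^3b$ is balanced, and
$$|\langle P^3b,1_A\rangle|\le\|P^3b\|_\infty\min(|A|,|V(H)\setminus A|).$$
Now apply (T1) and the expansion of $H$ to $P^3b$.

(c) This follows from the walk counts in $M$. $\square$

## 4. Linkages with switches

A *cell system* consists of $Q$ disjoint *cells* of size $\lfloor N/Q\rfloor$ in each level of $M$, a spanning subgraph $H\subseteq M$, and a number $p\le1$ with $1/p\lesssim1$, satisfying the following two conditions.

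**(C1)** Let $R\cup J$ have size at most 50 and diameter at most 100, with every vertex of $J$ free over $R$. Let $E$ be a set of edges inside $R\cup J$, each meeting $J$. For $v\in J$, let $C_v$ be a cell in the level of $v$. Then, for uniform $\gamma\in\Gamma_R$,
$$\Pr(\gamma v\in C_v\text{ for all }v\in J,\ \gamma E\subseteq H)=(1+o(1))Q^{-|J|}p^{|E|}.$$

**(C2)** For every lower cell $\alpha$ and upper cell $\beta$, the graph $H[\alpha,\beta]$ has a fractional perfect matching with all values $(1+o(1))/(ps)$.

Fix a cell system for this section. By (C1), each vertex has $(1+o(1))s$ neighbours in each cell of the other level, and $(1+o(1))ps$ of these are neighbours in $H$. Also, $H[A,A']$ is rich whenever $A$ and $A'$ are nonempty unions of lower and upper cells, respectively.

We often use an *experiment* of the following kind. It generates at most 50 named vertices, forming a set of diameter at most 100, in boundedly many steps.

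- The first step picks a uniform vertex of a given level, or a uniform edge.
- Each later step takes a set $R$ of earlier vertices. By a $\Gamma$-equivariant rule, it picks a uniform member of a $\Gamma_R$-orbit of tuples of distinct vertices free over $R$.
- Each named vertex $v$ is required to lie in a given union of $\delta_vQ$ cells of its level. Some named edges created in each step are required to lie in $H$. The named vertices must be distinct in every outcome that meets all the requirements.

**Lemma 5.** *Run such an experiment with each step conditioned on its requirements. Then, for every named edge $uv$ and every $f\in E(M)$,*
$$\Pr(uv=f)\lesssim\frac1{\delta_u\delta_vNd}.$$

*Proof.* Let $\pi=p^{a}\prod_w\delta_w$, where $a$ is the number of edges required to lie in $H$. By (C1), the conditioned law has density at most $(1+o(1))/\pi$ with respect to the unconditioned law.

The unconditioned law is $\Gamma$-invariant, so under it $uv=f$ has probability $1/(Nd)$. Given this event and the $\Gamma$-orbit of the outcome, the outcome is uniform on a $\Gamma_f$-orbit. All vertices outside $f$ are free over $f$. So by (C1) the requirements hold with conditional probability at most $(1+o(1))\pi/(p\delta_u\delta_v)$. $\square$

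Let $U_0,\dots,U_{156}$ be disjoint vertex sets, lying alternately in the two levels. A *linkage* is a union of perfect matchings of $H[U_{t-1},U_t]$, one for each $t$. Its paths, directed from $U_0$ to $U_{156}$, are its *strands*.

Let $(\Lambda_0,\Lambda_1,\Lambda_2)$ be a triple of edge-disjoint linkages. A *switch* consists of some disjoint subpaths of each $\Lambda_i$, together with a redistribution of their edges among the three linkages, called *toggling*, such that:

- the new edges of $\Lambda_i$ form disjoint directed paths, with the same sets of first, last and interior vertices as before;
- for $i=1,2$, the pairing of first and last vertices is unchanged;
- for $i=0$, two *main paths* exchange their last vertices, and the pairing is otherwise unchanged.

A triple with a family of vertex-disjoint switches *links* a set $X\subseteq U_0$ if the following holds. Join two strands of $\Lambda_0$ whenever they contain the two main paths of a switch. Then all strands starting in $X$ lie in one component.

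**Proposition 6.** *Let each $U_t$ be a union of $n_0$ cells, where $F^2/2\le n_0\le F^2$. Let $X\subseteq U_0$ be a union of between $F$ and $2F$ cells, and let $1\le g\le s/F^2$. Then there are $3g$ edge-disjoint linkages forming $g$ triples, each of which links $X$.*

*Proof.* By complementation we may assume that $U_0$ is lower. Put $Y_0=X$. For $t\ge1$, let $Y_t\subseteq U_t$ be a union of $F^{3/2}$ cells. We first place the switches inside the sets $Y_t$, and then complete the matchings.

### Step 1: one switch

Let $A$ be a $(k-1)$-set, and let $a,b,c_1,c_2$ be distinct elements outside it. A *theta* is the union of the three paths
$$P_0:\ Aa,\ Aab,\ Ab,\qquad\quad P_i:\ Aa,\ Aac_i,\ Ac_i,\ Abc_i,\ Ab\quad(i=1,2),$$
where juxtaposition means union. Colour the edges of $P_0,P_1,P_2$, in order, by
$$(1,2),\qquad(0,1,0,1),\qquad(2,0,2,0).$$
A second colouring is obtained by interchanging the two colours on each path.

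In the two colourings, colour 0 forms the two perfect matchings of the 8-cycle $P_1\cup P_2$. Colour $i\in\{1,2\}$ forms those of the 6-cycle $P_0\cup P_i$. For each colour, call the upper vertices of its cycle *inputs* and the lower ones *outputs*. Number both by $\mathbb Z_4$ or $\mathbb Z_3$, so that the first matching is $j\mapsto j$ and the second is $j\mapsto j+1$.

Take three disjoint thetas, each with the first colouring. In each colour, join output $j$ of one theta to input $j$ of the next by a path of that colour. There is one exception: in colour 0, join output $j$ of the second theta to input $\sigma(j)$ of the third, where
$$(\sigma(0),\sigma(1),\sigma(2),\sigma(3))=(1,3,0,2).$$
The interiors of the connecting paths are disjoint from each other and from the thetas.

Toggling recolours all three thetas. In colours 1 and 2, the overall map changes from $j\mapsto j$ to $j\mapsto j+3=j$. In colour 0, it changes from $\sigma$ to $j\mapsto\sigma(j+2)+1$, whose values are $(1,3,2,0)$. So this is a switch, with main paths starting at inputs 2 and 3.

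### Step 2: a random system of switches

Let $\tilde X$ be a union of upper cells, disjoint from all $U_t$, with $|\tilde X|=|X|$. Let $T$ be a spanning tree of $H[X,\tilde X]$, to be chosen below. Take a walk $a_1,a_2,\dots$ in $T$ that starts in $X$, visits every vertex, and uses each edge at most twice.

For each $i$ we build a switch $S_i$ *anchored* at $a_i$. Its thetas occupy positions $\ell=1,2,3$ if $i$ is odd, and $\ell=4,5,6$ if $i$ is even. A theta in position $\ell$ must lie in $H[Y_{26\ell-1},Y_{26\ell}]$.

To generate a theta, choose the lower vertex $Aa$ uniformly at distance 4 or 5 from the anchor, according to parity. Choose $a$ uniformly among the elements common to this vertex and the anchor. Choose $b,c_1,c_2$ uniformly among the elements in neither. Condition on the theta lying in the required graph. All its vertices are at distance between 4 and 8 from the anchor, so each takes any fixed value with probability at most $d^{-4+o(1)}$.

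Besides the connecting paths inside the switches, we add the following paths in colour 0.

- For odd $i$, join one main output of $S_i$ to a main input of $S_{i-1}$, and the other to a main input of $S_{i+1}$, when these switches exist. Use each input at most once.
- Join each $v\in X$ to a main input of one switch anchored at $v$.

Every connecting path is a wire, conditioned to lie in $H$ and to run through consecutive sets $Y_t$. Its ends are at distance at most 17, so this makes sense by (C1).

Call the thetas and wires *objects*. The *private* vertices of a theta are all its vertices, and those of a wire are its interior vertices. Suppose no two objects share a private vertex. Then each colour forms a matching between $Y_{t-1}$ and $Y_t$, and every triple of edge-disjoint linkages extending the three colours links $X$.

Let $\mu(f)$ be the expected number of objects containing the edge $f$. Let $n_t$ be the number of pairs of cells in $Y_{t-1}\times Y_t$, so that $F^{5/2}\le n_t\le F^3$. We claim that $T$ can be chosen so that
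$$\mu(f)\lesssim\frac{F}{n_ts}\qquad\text{for all }t\text{ and all }f\in M[Y_{t-1},Y_t].\tag{2}$$

Apply Lemma 5 to a uniform anchor in $X$, a theta at this anchor, and the wire joining them. It shows that the wires starting in $X$ contribute
$$\lesssim\frac{|X|Q^2}{n_tNd}\le\frac{2F}{n_ts}.$$

For an edge $e$ of $H[X,\tilde X]$, there are boundedly many kinds of thetas anchored at an end of $e$, and of wires between two such thetas. Let $w_e(f)$ be the sum, over these kinds, of the probability of containing $f$. The remaining objects contribute at most $3\sum_{e\in T}w_e(f)$ to $\mu(f)$. By (W2), $w_e(f)\le d^{-3+o(1)}$.

Choose $T$ uniformly. By (T4) and Lemma 4(a),
$$\Pr(e\in T)=O\big(|X|/|E(H[X,\tilde X])|\big).$$
So Lemma 5, starting from a uniform edge of $H[X,\tilde X]$, gives $\mathbb E\sum_{e\in T}w_e(f)\lesssim F/(n_ts)$. Here the named vertices are distinct, because any two of them belong to the same theta or are required to lie in disjoint sets.

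Since $F/(n_ts)\ge1/d$, (T3) and (T4) show that (2) fails for a given $f$ with probability at most $\exp(-d^{2-o(1)})$. There are only $e^{O(d)}$ edges, so the claim follows. Fix such a tree $T$.

### Step 3: making the systems disjoint

For a given $t$, write
$$U=U_{t-1}\cup U_t,\qquad Y=Y_{t-1}\cup Y_t,\qquad U'=U\setminus Y,\qquad r=n_0ps.$$
The graph $H[U']$ is rich, with degrees $(1+o(1))r$. Let $\rho$ be its routing function from Section 3. For any lower cell $\alpha$ and upper cell $\beta$ in $U$,
$$\sum_{e\in M[\alpha,\beta]}\rho_e(f)\lesssim F^{-4}.\tag{3}$$
Indeed, there are $(1+o(1))Nd/Q^2$ such edges $e$. Apply Lemma 5 to a uniform one, the vertices $u^*,v^*$, and their wire. The set $U'$ has at least $F^2/3$ cells in each level, so the wire contains $f$ with probability $\lesssim Q^2/(F^4Nd)$.

Take $g$ independent copies of the system in Step 2. Use one independent variable for each theta. For each wire, use one independent variable listing a random choice for every possible pair of ends. Each object then depends on at most three variables, and each variable affects $O(1)$ objects.

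A bad event is that two given objects of one copy share a private vertex, or that two given objects of different copies share an edge. Summing (2) over the edges at a vertex shows that, in one copy, a fixed vertex is private to $\lesssim F^{-1/2}$ objects in expectation. Also $g\mu(f)=o(1)$. So the bad events pairing a given object with objects independent of it have total probability $o(1)$.

The only other possible conflicts are between two wires attached to a common theta. Each wire is in $O(1)$ such pairs, and each pair conflicts with probability at most $d^{-1+o(1)}$ by (W1). Thus (T2) applies. Condition on no bad event occurring.

We claim that, with positive probability, for every copy, every $t$ and every $f$,
$$\sum_{e}\rho_e(f)\lesssim\frac1{F^3s}\le\frac1{Fr},\tag{4}$$
where $e$ runs over the edges of that copy between $Y_{t-1}$ and $Y_t$.

Before conditioning, the expectation of this sum satisfies (4), by (2) and (3). Each object contributes at most $d^{-3+o(1)}$ by (W2), since both ends of $e$ lie outside $U'$. Split the objects into $O(1)$ families, within each of which no two objects share a variable. By (T2), we may apply (T3) to each family, taking $\lambda_i$ to be 8 times the unconditioned expected contribution of the $i$th object. The failure probability is at most $\exp(-d^{2-o(1)})$, and a union bound proves the claim. Fix such an outcome.

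### Step 4: completing the matchings

Fix $t$. The $3g$ colours prescribe edge-disjoint matchings $K_1,\dots,K_{3g}$ in $H[Y]$. We must extend them to edge-disjoint perfect matchings of $H[U]$.

Let $n\in[s/F,2s/F]$ be a power of 2, so that $3g\le3n/F$. By Lemma 4(a), we may apply (T5) separately to each graph $H[\alpha,\beta]$ with $\alpha,\beta$ cells in $U$. This splits $H[U]$ into $H_1,\dots,H_n$ such that
$$\|\varphi\|_{H_i[\alpha,\beta]}=(1+o(1))\,\|\varphi\|_{H[\alpha,\beta]}/n\tag{5}$$
for all $i,\alpha,\beta,\varphi$.

Let $H'$ be $H[U']$ with the edges of $H_1,\dots,H_{3g}$ removed. Then $\|\varphi\|_{H'}=(1-o(1))\|\varphi\|_{H[U']}$. Averaging (C2) gives a fractional perfect matching $y$ of $H[U]$ with all values $(1+o(1))/r$. Let $y'$ be its restriction to $H'$.

For $i\le3g$, define $x_i$ as follows, with value zero elsewhere.

- On $K_i$, it equals 1.
- At each vertex of $Y$ not covered by $K_i$, it spreads total weight 1 equally over the $(1+o(1))r/n$ edges of $H_i$ leading to $U'$.
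- On $H_i[U']$, it equals $F^{-1/2}n/r$.

The function $b_i=1-\partial(x_i+y')=\partial(y-y'-x_i)$ vanishes on $Y$. Take any $\varphi$ on $U'$ and extend it as in (1). We bound the contributions to $\langle b_i,\varphi\rangle=\sum(y-y'-x_i)\nabla\varphi$, in units of $\|\varphi\|_{H[U']}/r$.

- The weights of $x_i$ on $K_i$ contribute $\lesssim F^{-1}$, by (1) and (4).
- All other weights on edges meeting $Y$ contribute $\lesssim F^{7/2}F^{-4}=F^{-1/2}$. This uses (5), (1) and (3), and the fact that at most $2F^{7/2}$ pairs of cells meet $Y$.
- The weights inside $U'$ contribute $O(F^{-1/2}+g/n)$, by (5).

Hence $|\langle b_i,\varphi\rangle|\le o(1/r)\|\varphi\|_{H'}$. By (T1), we can change $y'$ by $o(1/r)$ on each edge to obtain $y_i:E(H')\to[0,2/r]$ with $\partial(x_i+y_i)=1$.

The supports of the $x_i$ are already disjoint. To separate the $y_i$, give each edge of $H'$ independently to a uniformly random one of the $3g$ colours. Put $\tilde y_i=3g\,y_i$ on the edges given to $i$, and zero elsewhere. Each value $\tilde y_i(e)$ has mean $y_i(e)$, is at most $6g/r\le F^{-3}$, and has variance at most $2F^{-3}/r$.

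Put $b_i'=\partial(y_i-\tilde y_i)$, and let $P$ be the operator of $H[U']$. Bernstein's inequality and Lemma 4(c) give
$$\Pr\big(|b_i'(v)|>1/F\big)\le e^{-\Omega(F)},\qquad \Pr\big(|P^3b_i'(v)|>d^{-1.2}\big)\le\exp(-d^{0.6-o(1)}).$$
In the second bound, the summands are at most $d^{-2+o(1)}$ and the total variance is at most $d^{-3+o(1)}$. Both probabilities are $d^{-\omega(1)}$, and both events depend only on edges within bounded distance of $v$. By (T2), we can avoid all these events.

Lemma 4(b) and (5) now give
$$|\langle b_i',\varphi\rangle|\le O\Big(\frac1{Fr}\Big)\|\varphi\|_{H[U']}\le F^{-1/2}\,\frac nr\,\|\varphi\|_{H_i[U']}.$$
By (T1), the error $b_i'$ can be corrected on $H_i[U']$ without making $x_i$ negative. We obtain a fractional perfect matching that equals 1 on $K_i$ and is supported inside the support of $x_i+\tilde y_i$. These supports are pairwise disjoint. Rounding by (T1) gives the required perfect matchings. $\square$

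## 5. An exact decomposition into layered graphs

Let $G\in\{M_k,O_k\}$. The *sides* of $M_k$ are its two levels, and the only side of $O_k$ is its whole vertex set. Each side has $N$ vertices.

An *arc* is an ordered pair of adjacent vertices. Let $B$ be the bipartite double cover of $G$. It has vertices $v^+,v^-$ for $v\in V(G)$, and we identify its edge $u^+v^-$ with the arc $(u,v)$. It has one component for each side. We identify each component with $M$, taking the vertices $v^+$ as the lower level. As $G$ has no odd cycle shorter than $2k+1$, the projection $B\to G$ is injective on balls of radius 100.

**Proposition 7.** *There is a set $Z$ of fewer than $2Q$ vertices such that $G$, minus a perfect matching if $d$ is odd, decomposes into spanning oriented graphs $D$ with the following properties.*

*(a) All in- and outdegrees of $D$ equal some $r_D\in[d/(2mL),\,2d/L]$.*

*(b) $V(G)\setminus Z$ has a partition into equal layers $V_0,\dots,V_{L-1}$, depending on $D$. Every arc of $D$ goes from some $V_t$ to $V_{t+1}$ (indices modulo $L$), from $V_{L-1}$ to $Z$, or from $Z$ to $V_0$.*

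*(c) Each layer is divided into $F^2$ parts. There is $H\subseteq G$ such that the lifts of the parts and of $H$ form a cell system in each component of $B$. Every edge of $H$ between consecutive layers belongs to $D$.*

*Proof.* Let $Z$ contain $N\bmod Q$ vertices of each side, at pairwise distances greater than 200. Apply the Hajnal–Szemerédi theorem to the 200th power of $G$. It partitions the rest of each side into sets of size $Q$, within which all distances exceed 200.

### Random choices

Put $\varepsilon=L^{-150}$ and $\eta=L^{-154}$. Make the following choices independently.

- For each $j\in\{0,\dots,m\}$, map each of the $Q$-sets to $\mathbb Z_L\times[F]^2$ by a uniform bijection. This gives every $v\notin Z$ a $j$th *label*, whose first coordinate we call $\theta_j(v)$.
- Give each edge of $G$ a *list*, which is a uniform ordering of $\{0,\dots,m\}$.
- Give each edge a *type* $1,2,3,4$ or $5$, with respective probabilities $\eta,\ \eta,\ \varepsilon,\ \frac12,\ \frac12-2\eta-\varepsilon$.

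Within a ball of radius 100, all labels are independent. Let $H^{(j)}$ consist of the type 5 edges whose list begins with $j$, and put $p=(\frac12-2\eta-\varepsilon)/(m+1)$.

The *ordinary classes* are the pairs $(j,a)$ with $1\le j\le m$ and $1\le a\le(L-1)/2$. There is one further class, the *buffer* $(0,1)$. A class $c=(j,a)$ partitions $V(B)$ into the *slices*
$$\{v^+:\theta_j(v)=t\}\cup\{v^-:\theta_j(v)=t+a\}\qquad(t\in\mathbb Z_L),$$
where both lifts of $Z$ are added to the slice with $t=-a/2$.

An arc is *eligible* for $c$ if it lies inside a slice of $c$. Equivalently, $\Delta_j=a$, where for $u,v\notin Z$ and $z\in Z$ we put
$$\Delta_j(u,v)=\theta_j(v)-\theta_j(u),\qquad\Delta_j(z,v)=2\theta_j(v)=-\Delta_j(v,z).$$
So for each $j$, an edge has at most one orientation and class $(j,a)$ for which it is eligible. *Assign* the edge this orientation and class, using the first $j$ in its list for which they exist.

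The values $\Delta_0,\dots,\Delta_m$ of an arc are independent and uniform. This remains true given the labels of one end, provided that the other end is not in $Z$. So every arc is assigned to $c$ with the same probability $q_c$, and $\frac1{(m+1)L}\le q_c\le\frac1L$. Choose $\tau_c\in[0.4,0.6]$ so that
$$r_c=q_cd\,(1-2\eta+\tau_c\eta)$$
is an integer.

In each component of $B$, consider the following triples $(S,\omega,r)$. The weight $\omega$ is zero on all arcs not mentioned.

- **(i)** $S$ is the part of a slice of a class $c$ in this component, and $r=r_c$. An arc in $S$ assigned to $c$ has weight $\tau_c$ if it has type 1, weight 0 if it has type 2, and weight 1 otherwise.
- **(ii)** $S$ consists of the lower vertices with one given $j$th label and the upper vertices with one given $j$th label, and $r=ps$. The arcs in $S$ that project to $H^{(j)}$ have weight 1.

In both cases $b=r1_S-\partial\omega$ is balanced. We claim that the random choices can be made to satisfy the following.

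**(R1)** Every arc is eligible for some ordinary class.

**(R2)** Take $R,J,E$ as in (C1), in a component of $B$. Prescribe up to three labels for each vertex of $J$, and the type and first two list entries for each edge of $E$. The proportion of $\gamma\in\Gamma_R$ for which $\gamma J$ and $\gamma E$ have these values is $(1+o(1))$ times the probability of these values under independent choices.

**(R3)** For all triples in (i) and (ii), $\|b\|_\infty\le d^{0.6}$ and $\|P^3b\|_\infty\le d^{-0.4}$, where $P$ is the operator of $M$.

An arc violates (R1) with probability $(\frac{L+1}{2L})^m=d^{-\omega(1)}$.

In (R2), the target probability is $d^{-o(1)}$, and only an $O(1/d)$ proportion of the sets $\gamma J$ meet a lift of $Z$. The data at one vertex or edge influence the proportion by $O(1/d)$, and these influences sum to $O(1)$. By the bounded differences inequality, a deviation of $d^{-1/3}$ has probability $\exp(-\Omega(d^{1/3}))$.

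For (R3), condition first on the labels of $v$. Then $b(v)$ is a constant plus $d$ independent terms of size at most 1. Its mean is zero unless $v$ is adjacent to a lift of $Z$, in which case it is at most 1 in absolute value. Hoeffding's inequality gives the first bound with failure probability $\exp(-\Omega(d^{0.2}))$. It also follows that $\mathbb EP^3b(v)=O(1/d)$.

The labels at $w$ influence $P^3b(v)$ by at most $2dP^3(v,w)+dP^4(v,w)$. The data on an edge $ww'$ influence it by at most $P^3(v,w)+P^3(v,w')$. By Lemma 4(c), and since $P$ is an $\ell_2$-contraction, the squares of these influences sum to $O(1/d)$. So the second bound also fails with probability $\exp(-\Omega(d^{0.2}))$.

Each bad event involves $d^{O(1)}$ variables, and each variable is involved in $d^{O(1)}$ bad events. Thus (T2) proves the claim. Fix such a choice. By summation, (R2) also applies to less specific prescriptions.

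### Step 1: regular subgraphs

By (R3) and Lemma 4(b), each function $b$ equals $\partial x$ for some $x$ on $E(M)$ with $\|x\|_\infty\le d^{-0.4+o(1)}$. By Lemma 3(a), we can move $x$ onto any rich graph with vertex set $S$, keeping $\|x\|_\infty=o(1)$.

In case (ii), use the support of $\omega$, which is rich by (R2). Then $(\omega+x)/(ps)$ is the fractional matching required by (C2). Condition (C1) follows from (R2). So the $j$th labels and $H^{(j)}$ give a cell system in each component of $B$.

In case (i), use the type 1 arcs in $S$ assigned to $c$. They also form a rich graph by (R2). Round $\omega+x$ by (T1). Doing this for all slices gives an oriented graph $D_c$ with all in- and outdegrees $r_c$. It consists of all arcs of types 3, 4 and 5 assigned to $c$, and some of those of type 1.

### Step 2: the leftover

The edges in no $D_c$ form a regular graph $G_0$. Its degree $d_0$ satisfies $d_0\equiv d\pmod2$ and
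$$(1-o(1))\eta d\le d_0\le(2+o(1))\eta d.$$

Every vertex set $A$ with $1\le|A|\le|V(G)|/2$ is left by at least $d_0$ edges of $G_0$. This is clear if $|A|=1$. If $2\le|A|\le d^{3/2}$, the absence of 4-cycles gives at least $|A|(d_0-O(d^{3/4}))$ such edges. For larger $A$, use the type 2 edges. They all lie in $G_0$ and lift to a rich spanning subgraph of each component of $B$, so at least $d^{-o(1)}|A|$ of them leave $A$.

If $d$ is odd, Tutte's theorem therefore gives a perfect matching of $G_0$, which we remove. Give the remaining graph an Eulerian orientation, with in- and outdegrees $r_0\le2\eta d$. Using (R1), add each of its arcs to an ordinary class for which it is eligible.

Fix one ordinary class $c_1$. Set the target degrees $r'_{c_1}=r_{c_1}+r_0$, and $r'_c=r_c$ for all other classes. We restore regularity by moving arcs between classes for which they are eligible. From now on, degrees are taken in $B$.

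### Step 3: correcting degrees outside one slice

Let $U$ be the buffer slice with $t=0$. Let $v\in V(B)\setminus U$, and let $c,c'$ be ordinary classes with different first coordinates. By (R2), there are at least
$$(1-o(1))\frac{\varepsilon d}{(m+1)L^3}\ge4\eta d$$
type 3 arcs between $v$ and $U$ that are assigned to $c$ and eligible for $c'$.

At $v$, at most $r_0$ units of degree must be transferred to $c_1$. Each unit is transferred by moving one such arc, or two if an intermediate class with a different first coordinate is needed. These moves affect no other vertex outside $U$. So we obtain graphs $D_c'$ that have the target degrees at every vertex outside $U$. The buffer has not been changed.

### Step 4: correcting degrees inside that slice

Let $c=(j,a)$ be ordinary, and let $S$ be the part of one of its slices in a component of $B$. On $S$, the error $r_c'-\deg_{D_c'}$ vanishes outside $U$. It equals $\partial x$, where $x$ is the restriction to $S$ of
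$$(1_{D_c}-1_{D'_c})+\frac{r_c'-r_c}{r_c}\,1_{D_c}.$$
The second term is at most $4mL\eta\le\varepsilon$. The first is bounded by 1 and supported on arcs of types 1, 2 and 3.

Reroute the first term along unconditioned wires, as in the proof of Lemma 3(a) with $H=M$. Here $\sum_e\rho_e(f)=25$ and $\rho_f(f)=0$. Moreover, $\rho_e(f)$ is constant as $e$ ranges over a $\Gamma_f$-orbit. By (R2), only an $O(\varepsilon)$ proportion of each orbit with $\rho_e(f)>0$ has type 1, 2 or 3. So the error equals $\partial x$ for some $x$ on $E(M)$ with $\|x\|_\infty=O(\varepsilon)$.

Among the type 4 arcs inside $S\cap U$, let $E^-$ consist of those whose list begins $(j,0)$, and $E^+$ of those whose list begins $(0,j)$. The arcs of $E^-$ are currently in class $c$, and those of $E^+$ are in the buffer. All of them are eligible for both classes.

By (R2), Lemma 3(b) applies on $S\cap U$ with $\kappa=L^{-49}$. Indeed, a wire follows either alternating pattern with probability $(1+o(1))L^{-48}(2m(m+1))^{-25}$. We obtain a correction with the prescribed signs and with values $O(L^{147}\varepsilon)=o(1)$. Round it by (T1). Move the arcs with value $1$ from the buffer to $c$, and those with value $-1$ from $c$ to the buffer.

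Different pairs $(c,S)$ use disjoint sets of arcs. After all these corrections, every ordinary class is regular of its target degree. The union of all classes is regular, so the buffer is also regular, of its original degree.

This gives (a). For the class $(j,a)$, take $V_t=\theta_j^{-1}(a/2+ta)$, with parts given by the $j$th labels, and take $H=H^{(j)}$. Then (b) holds because every arc is eligible for its class, and (c) holds because no type 5 arc was moved. $\square$

## 6. Proof of Theorem 1

It suffices to decompose each graph $D$ from Proposition 7 into Hamilton cycles.

Viewed in $B$, the graph $D$ is a disjoint union of $L$ regular bipartite graphs, one on each slice. They join $V_t^+$ to $V_{t+1}^-$ for $0\le t\le L-2$, and $(V_{L-1}\cup Z)^+$ to $(V_0\cup Z)^-$. We colour each of them properly with the same $r_D$ colours. Each colour is then a directed 2-factor of $G$, and each of its cycles passes through all the layers in order.

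**Blocks and zones.** Divide the colours into at most $3F^4$ groups, each of size at most $s/F^2$. Give each group its own *block* of $156F$ consecutive slices, avoiding the slice that contains $Z$. This is possible since $468F^5=o(L)$.

Consider a group of $g$ colours, which we call *active* in its block. Give each active colour two helper colours, with all $3g$ colours distinct. Index the parts of each layer by $[F]^2$, viewed as rows and columns. Divide the block into $F$ *zones* of 156 slices each. In zone $\nu$, define *host* parts and a *root set* as follows.

- If $\nu\le F/2$, the hosts are rows $\nu,\dots,F$ of each layer. The root set is row $\nu$ of the last layer of the zone.
- If $\nu>F/2$, the hosts are rows $1,\dots,\nu$ of each layer. The root set lies in the first layer of the zone. It consists of row $\nu$ and the host parts in column 1.

Lift the layers of a zone to $B$ with alternating signs. In each component of $B$, apply Proposition 6 to the hosts, with $X$ the root set. When $\nu\le F/2$, read the layers backwards; the definition of a switch is symmetric under reversal. In each triple, give $\Lambda_0$ an active colour, and give $\Lambda_1,\Lambda_2$ its helpers.

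In each of the $3g$ colours, match every non-host part to the part with the same index in the next layer. To do this with edge-disjoint matchings, multiply the fractional matching in (C2) by $3g$. Its values remain below 1, so rounding gives a $3g$-regular subgraph, and König's theorem applies.

We now have $3g$ edge-disjoint perfect matchings in each slice of the block. Do this for all blocks. The uncoloured part of every slice is still regular, so König's theorem completes the colouring.

**All cycles of one colour are linked.** Fix a colour, and consider its paths through the block in which it is active. Call two of them *linked* if they are connected by a chain of switches in which this colour is active. We show that all paths starting in a given side of $G$ are linked. Zones have even length, so these paths lie in that same side at every zone boundary.

Let $\nu\le F/2$. A path that is in row $\nu$ at the middle of the block has stayed in that row since the end of zone $\nu$. So all such paths are linked by zone $\nu$. The root set of zone $F/2+1$ meets each of these rows and contains row $F/2+1$. So all paths in rows $1,\dots,F/2+1$ at the middle of the block are linked.

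Suppose inductively that all paths in rows $1,\dots,\nu-1$ at the start of zone $\nu$ are linked. Zone $\nu$ links the paths in row $\nu$ to them through column 1. Together, these paths occupy exactly rows $1,\dots,\nu$ at the end of the zone. Taking $\nu=F$ proves the assertion.

Every cycle of the colour passes through the block. So if $G=O_k$, all its cycles are linked.

If $G=M_k$, follow the colour from each vertex in the first layer of the block until it first returns to that layer. The layer has more than $|Z|$ vertices, so one of these paths avoids $Z$. It has odd length $L$, and therefore joins the two sides. Hence all cycles are linked in this case too.

**Toggling.** The switches are edge-disjoint, and the paths of any one colour in different switches are internally disjoint. So the switches can be toggled independently. Choose their states to minimize the total number of cycles over all colours.

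In this state, the two main paths of each switch lie on the same cycle. Otherwise, toggling that switch would merge two cycles of its active colour and leave the number of cycles in every other colour unchanged.

Fix a colour, and let $\Phi$ and $\Phi^*$ be its 2-factors before and after toggling. In both, replace each path of each switch by a single arc. The resulting factors have the same vertex set and differ only in the main arcs. The four ends of the main arcs of any switch lie on one cycle of $\Phi^*$. Hence the vertices of each cycle of $\Phi$ lie on one cycle of $\Phi^*$, and linked cycles of $\Phi$ lie on the same one.

All cycles of $\Phi$ are linked, so $\Phi^*$ is a Hamilton cycle. This proves that $G$ has a Hamilton decomposition.

**Counting.** The slices outside the blocks, taken over all $D$, contain $(1-o(1))|E(G)|$ edges. Their proper colourings were arbitrary and are not changed by toggling.

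By the Egorychev–Falikman bound on permanents, an $r$-regular bipartite graph with $n$ vertices on each side has at least $\prod_{i=1}^r(i/e)^n\ge(r/e^2)^{rn}$ proper $r$-edge-colourings. Since $r_D=d^{1-o(1)}$, we obtain $d^{(1-o(1))|E(G)|}$ Hamilton decompositions, even after dividing by at most $d!$ to forget the names of the colours. The upper bound $d^{|E(G)|}$ is trivial.

Finally, if $G$ has $h$ Hamilton cycles, then it has at most $h^{\lfloor d/2\rfloor}$ Hamilton decompositions. Hence $h\ge d^{(1-o(1))|V(G)|}$, while trivially $h\le d^{|V(G)|}$. $\square$

## References

1. N. Biggs, An edge-colouring problem, *Amer. Math. Monthly* 79 (1972).
2. N. Biggs, Some odd graph theory, *Ann. New York Acad. Sci.* 319 (1979).
3. D. Bradač and O. Janzer, Hamiltonicity of regular sublinear expanders, arXiv:2605.15043.
4. A. Ferber, G. Kronenberg and E. Long, Packing, counting and covering Hamilton cycles in random directed graphs, *Israel J. Math.* 220 (2017).
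5. R. J. Gould, Updating the Hamiltonian problem: a survey, *J. Graph Theory* 15 (1991).
6. B. Haeupler, B. Saha and A. Srinivasan, New constructive aspects of the Lovász local lemma, *J. ACM* 58 (2011).
7. N. Harvey and N. Olver, Pipage rounding, pessimistic estimators and matrix concentration, *Proc. SODA* (2014).
8. D. Kühn and D. Osthus, Hamilton decompositions of regular expanders: a proof of Kelly's conjecture for large tournaments, *Adv. Math.* 237 (2013).
9. R. Lyons and Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.
10. A. Marcus, D. Spielman and N. Srivastava, Interlacing families II: mixed characteristic polynomials and the Kadison–Singer problem, *Ann. of Math.* 182 (2015).
11. G. Meredith and E. Lloyd, The footballers of Croam, *J. Combin. Theory Ser. B* 15 (1973).
12. A. Merino, T. Mütze and Namrata, Kneser graphs are Hamiltonian, arXiv:2212.03918.
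13. T. Mütze, Proof of the middle levels conjecture, *Proc. London Math. Soc.* 112 (2016).
14. T. Mütze, J. Nummenpalo and B. Walczak, Sparse Kneser graphs are Hamiltonian, *J. London Math. Soc.* 103 (2021).
15. T. Mütze and F. Weber, Construction of 2-factors in the middle layer of the discrete cube, *J. Combin. Theory Ser. A* 119 (2012).
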